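\documentclass[a4paper,fleqn,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\allowdisplaybreaks

\begin{document}

\title{Lattice gases without detailed balance:\\[0.2cm]
hydrodynamic limit, Fick's law and stationary measures in $d\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

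\begin{abstract}
We study nearest-neighbour exclusion processes on $\Z^d$, $d\ge5$, whose exchange rates are local, invariant under translations and under $x\mapsto-x$, and within a fixed small distance of a constant. We assume neither detailed balance, nor the gradient condition, nor attractiveness, and no non-trivial invariant measure is known in advance. An example is the two-temperature Ising lattice gas at high temperatures.

We derive a nonlinear diffusion equation as the hydrodynamic limit. Local equilibrium and Fick's law hold with algebraic errors, uniformly in the initial configuration. There is exactly one extremal stationary measure for each density, and every stationary measure is a mixture of these. The proof rests on heat-kernel bounds for the discrete derivatives of the semigroup. We represent the derivatives by a signed linear flow that lives either on the holes or on the particles, and we repeatedly switch this flow to the layer that is locally in the majority.
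\end{abstract}

\section{Introduction}

Section~\ref{ss.back} describes the problem and earlier work. The model is introduced in Section~\ref{ss.model} and the results are stated in Section~\ref{ss.res}. Section~\ref{ss.out} explains how the proof is organised.

\subsection{Background and motivation}\label{ss.back}

A lattice gas with local, positive and reflection-symmetric rates is expected to obey Fick's law at high temperature. The general methods for proving this start from a known family of invariant measures. This is true of the entropy methods \cite{GPV,Y}, of the non-gradient method \cite{Q,V,VY}, of its extension to non-reversible rates that preserve the Bernoulli measures \cite{Ko}, and of its quantitative version \cite{FGW}. See \cite{KL,S} for overviews.

An arbitrarily small change of the rates destroys this starting point. Garrido, Lebowitz, Maes and Spohn \cite{GLMS} argued by perturbation theory that the steady states of anisotropic reflection-symmetric lattice gases typically have correlations that decay like a quadrupole field. See \cite{MR} for expansions around symmetric exclusion and \cite{CGLV} for simulations. Such steady states are out of reach of the usual high-temperature theory of Gibbs measures. Two basic questions therefore arise even close to infinite temperature. Is the steady state determined by its density? Does the density follow a diffusion equation?

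We know of two lines of work that dispense with explicit invariant measures for nonlinear conservative dynamics. Attractive one-dimensional systems can be treated on the Euler scale \cite{BGRS}, but attractiveness is a restrictive condition for speed-change rates \cite{GS}. Closest in spirit is the work of Bricmont and Kupiainen \cite{BK}, who prove diffusion for weakly nonlinear conservative coupled maps by renormalisation. Their variables are continuous and their total energy is finite, so the limit equation is linear.

Here we answer both questions for all small inversion-symmetric perturbations of symmetric exclusion in $d\ge5$, at all densities. The size of the perturbation does not depend on the scaling parameter.

\subsection{The model}\label{ss.model}

Let $\mathcal X=\{0,1\}^{\Z^d}$. For a nearest-neighbour bond $b$, let $\eta^b$ be $\eta\in\mathcal X$ with the values at the two ends of $b$ exchanged, and put $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$. Fix $R\ge1$ and let $U_b$ be the set of sites within distance $R$ of $b$.

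\begin{definition}{\bf [Weakly perturbed exclusion]}\label{d.model}
The process $(\eta_t)_{t\ge0}$ has generator $L=\sum_bc_b\nabla_b$ and semigroup $(P_t)_{t\ge0}$, where
\begin{itemize}
\item[(i)] $c_b$ depends only on the sites in $U_b$;
\item[(ii)] the family $(c_b)$ is invariant under translations and under $x\mapsto-x$;
\item[(iii)] $1\le c_b\le1+\epsilon$.
\end{itemize}
The current is $j_i(x)=c_{\{x,x+e_i\}}(\eta)[\eta(x)-\eta(x+e_i)]$.\hfill$\spadesuit$
\end{definition}

For instance, let $H$ be the Ising Hamiltonian, and give the bonds in direction $i$ the rate $\min(1,\ee^{-\nabla_bH/\Theta_i})$. After a linear change of time, Definition~\ref{d.model} covers all sufficiently large temperatures $\Theta_1,\dots,\Theta_d$.

\subsection{Main results}\label{ss.res}

Fix a smooth compactly supported $\chi\ge0$ on $\R^d$ whose integer translates sum to $1$. For $v\colon\Z^d\to[0,1]$ put $\tilde v=\sum_xv(x)\chi(\cdot-x)$. Given a matrix-valued function $\Psi$ with $\Psi'$ close to the identity $I$, let $\Phi_tu_0$ be the solution of
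\begin{equation}\label{pde}
\partial_tu=\dv\big(\Psi'(u)\nabla u\big)=\sum_{i,l}\partial_i\partial_l\Psi_{il}(u),\qquad u(0,\cdot)=u_0,
\end{equation}
provided by Lemma~\ref{l.pde}. We write $\Phi_tv$ for $\Phi_t\tilde v$. In the following theorems $d\ge5$ and $\epsilon\le\epsilon_0$, where $\epsilon_0=\epsilon_0(d,R)>0$.

\begin{theorem}{\bf [Local equilibrium and Fick's law]}\label{t.1}
There exist $a>0$, a matrix-valued $\Psi\in C^6$ with $\|\Psi'-I\|\le\frac12$, and a weakly continuous family $(\mu_\rho)_{\rho\in[0,1]}$ of translation-invariant stationary measures with densities $\rho$, such that the following holds. For every local $f$, every $\eta\in\mathcal X$ and $t\ge1$, with $u=\Phi_t\eta$,
\[
\big|\E_\eta f(\eta_t)-\mu_{u(0)}(f)\big|\le C_f\,t^{-a},\qquad
\big|P_tj_i(0)(\eta)+\big(\Psi'(u)\nabla u\big)_i(0)\big|\le C\,t^{-1/2-a}.
\]
\end{theorem}

\begin{theorem}{\bf [Hydrodynamic limit]}\label{t.2}
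Let $u_0\colon\R^d\to[0,1]$ be measurable. Consider initial laws under which $N^{-d}\sum_x\eta_0(x)\delta_{x/N}$ converges vaguely in probability to $u_0\,\dd x$. Then, for every $t>0$, $N^{-d}\sum_x\eta_{tN^2}(x)\delta_{x/N}$ converges vaguely in probability to $\Phi_tu_0\,\dd x$.
\end{theorem}

\begin{theorem}{\bf [Stationary measures]}\label{t.3}
Every stationary measure equals $\int\mu_\rho\,\mathsf m(\dd\rho)$ for a unique probability measure $\mathsf m$ on $[0,1]$.
\end{theorem}

\begin{remark}{\bf [Dimension]}
We expect the theorems to hold for $d\le4$ as well, but we do not prove this. The main use of $d\ge5$ is that the exponent $\frac75$ in Lemma~\ref{l.cons}(b) exceeds $1$.\hfill$\spadesuit$
\end{remark}

\subsection{Outline}\label{ss.out}

Section~\ref{s.ind} sets up an induction in time with two hypotheses: a bound on the first $K$ discrete derivatives of $P_tF$, and an approximate Fick's law. Section~\ref{s.flow} represents the derivatives by a signed flow on the holes or on the particles, and controls this flow while its layer is well populated. Section~\ref{s.switch} switches between the layers and advances the first hypothesis. Section~\ref{s.fick} advances the second hypothesis and proves the theorems. Appendix~\ref{s.app} treats the macroscopic equation.

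Several ingredients have known antecedents. Sup-norm bounds on discrete derivatives are classical \cite[Chapter I]{L}. A split into stability and consistency is used for zero-range processes in \cite{MMM}, and the diffusion constant is corrected scale by scale in \cite{BK}. Our martingale estimate resembles the weak-disorder argument for directed polymers \cite{B}. Taking many derivatives in order to absorb a fixed polynomial loss is a device of Nash--Moser theory \cite{M}.

\section{The induction}\label{s.ind}

Sections~\ref{ss.not} and~\ref{ss.mac} collect notation and analytic tools. Section~\ref{ss.hyp} states the induction hypotheses and draws their first consequences. Section~\ref{ss.short} starts the induction.

\subsection{Notation}\label{ss.not}

Put $\alpha=\frac1{10}$. We choose parameters
\begin{equation}\label{par}
1\gg\theta\gg\delta\gg\beta\gg\gamma\gg\tfrac1K\gg\zeta\gg\kappa\gg\tfrac1p\gg\iota\gg\tfrac1r\gg\tfrac1{\tau_0}\gg\tfrac1{T_0}\gg\epsilon ,
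\end{equation}
each sufficiently small given $d$, $R$ and those to its left, with $K,p,r$ integers. In an exponent such as $C\kappa$, the constant $C$ depends only on $d$ and on the parameters to the left of the one it multiplies. Multiplicative constants, including those in $\lesssim$, may depend on the parameters up to $\iota$. Dependence on $r$ is indicated. A quantity is \emph{negligible} at scale $\sigma$ if it decays faster than every power of $\sigma$.

We write $\|\cdot\|$ for the supremum norm. Let $\partial_xf(\eta)$ be the value of $f$ with $\eta(x)$ set to $1$ minus its value with $\eta(x)$ set to $0$, and let $\partial_B=\prod_{x\in B}\partial_x$. Note that $\partial_Bf$ does not depend on the sites in $B$. All functions on $\mathcal X$ are continuous with $\sum_x\|\partial_xf\|<\infty$. This class is preserved by $P_t$ and lies in the domain of the generator \cite[Theorem I.3.9]{L}. For $\lambda\ge1$ put
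\[
[F]_\lambda(x)=\sum_{B\ni x,\ |B|\le K}\lambda^{1-|B|}\|\partial_BF\|,\qquad
h_t(x)=C_0(1+t)^{\kappa-d/2}\,\ee^{-|x|/\sqrt{1+t}} .
\]
Here $C_0=C_0(d)$ is such that $q_t\le\frac12h_t$, where $q_t$ is the kernel of the random walk that jumps to each neighbour at rate $1$.

For a profile $v\in[0,1]^{\Z^d}$, let $F(v)$ be the expectation of $F$ under the product measure with means $v$. A number $\rho$ stands for the constant profile. The derivatives of this extension are
\[
D^kF(v)[g_1,\dots,g_k]=\sum_{x_1,\dots,x_k\text{ distinct}}g_1(x_1)\cdots g_k(x_k)\,\partial_{\{x_1,\dots,x_k\}}F(v),
\]
and $\|D^kF\|$ is the supremum of their modulus over $v$ and $\|g_i\|\le1$. The set of $g$ with $v+g\in[0,1]^{\Z^d}$ is convex, and every direction of norm at most $1$ is twice a difference of two of its elements. By polarisation, $\|D^kF\|$ is therefore controlled by the $k$-th derivatives of $F$ along segments in $[0,1]^{\Z^d}$. On such segments we use the Landau--Kolmogorov inequality for functions on $[0,1]$,
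\begin{equation}\label{LK}
\|f^{(k)}\|\lesssim\|f\|+\|f\|^{1-k/n}\|f^{(n)}\|^{k/n},\qquad k\le n\le K .
\end{equation}

\subsection{The macroscopic equation}\label{ss.mac}

Call $\Psi\colon\R\to\R^{d\times d}$ \emph{admissible} if $\|\Psi'-I\|_{C^5}\le\iota$. The next two lemmas are proved in Appendix~\ref{s.app}. We write $[\cdot]_{C^{1/2}}$ for the H\"older seminorm in space.

\begin{lemma}{\bf [Macroscopic flow]}\label{l.pde}
For admissible $\Psi$ and measurable $u_0\colon\R^d\to[0,1]$, equation \eqref{pde} has a solution $u_t=\Phi_tu_0$ with values in $[0,1]$. It is covariant under diffusive scaling and has the following properties.
\begin{itemize}
\item[(a)] $\|\nabla u_t\|\le C_1t^{-1/2}$ with $C_1=C_1(d)$, and $[\nabla u_t]_{C^{1/2}}\lesssim t^{-3/4}$. For $t/2\le t'\le t$,
\[
\|u_t-u_{t'}\|+\sqrt t\,\|\nabla u_t-\nabla u_{t'}\|\lesssim(1-t'/t)^{1/6}.
\]
\item[(b)] The first two derivatives of $\Phi_t$ on $L^\infty$ are bounded uniformly in $t$. The first derivative is $g\mapsto\int g(x)\pi_t(x,\cdot)\,\dd x$, where $\pi_t$ is the transition density, from time $0$ to time $t$, of the diffusion with generator $\sum_{i,l}\Psi'_{il}(u_s(x))\partial_i\partial_l$. Moreover,
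\[
\pi_t(x,z)+\sqrt t\,|\nabla_x\pi_t(x,z)|\lesssim t^{-d/2}\ee^{-|x-z|^2/Ct}.
\]
\item[(c)] For every partition of $\R^d$ into cubes $Q$ of side $\varrho\le\sqrt t$,
\[
\Phi_tu_0(z)-\Phi_tu_0'(z)\lesssim\frac{\varrho}{\sqrt t}+\sum_Qt^{-d/2}\ee^{-\dist(z,Q)^2/Ct}\Big(\int_Q(u_0-u_0')\Big)_+ .
\]
For lattice profiles and integer $\varrho$, the integrals may be replaced by sums.
\item[(d)] Let $C'$ be fixed before $\iota$. Suppose that $0\le w\le1$ solves $\partial_tw=\sum_{i,l}\partial_i\partial_l(\Psi_{il}(w)+f_{il})+\dv g$ on a time interval starting at $0$, with
\[
\|\nabla w_t\|+\|f_t\|_{C^1}+(1+t)^\alpha\|g_t\|\le C'(1+t)^{-1/2}.
\]
Then $\|w_t-\Phi_tw_0\|\lesssim t^{-\alpha}$ on that interval.
\end{itemize}
\end{lemma}

\begin{lemma}{\bf [Small balls]}\label{l.bar}
Let $\xi^1,\dots,\xi^k$, $k\le K$, be mutually orthogonal continuous martingales in $\R^d$, whose covariance rates are adapted and within $C\iota$ of $2I$. Then
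\[
\P\big(|\xi^l_t-y_l|\le\varrho\ \ \forall\,l\big)\lesssim\prod_{l=1}^k\Big(\frac{\varrho^2}{\varrho^2+t}\Big)^{d/2-C\iota}\ee^{-|\xi^l_0-y_l|^2/5(\varrho^2+t)} .
\]
\end{lemma}

We take $C_1$ so large that also $\sum_x|q_t(x+e_i)-q_t(x)|\le C_1(1+t)^{-1/2}$.

\subsection{The hypotheses and their consequences}\label{ss.hyp}

Let $m_t(x)=P_t\eta(x)$, viewed as a function of the initial configuration. For $f\colon\Z^d\to\R$ define differences centred at the midpoint of $\{0,e_i\}$ by
\[
\nabla^i_if=f(e_i)-f(0),\qquad\nabla^i_lf=\tfrac14\big[f(e_l)+f(e_i+e_l)-f(-e_l)-f(e_i-e_l)\big],\quad l\ne i .
\]
The error in Fick's law is
\[
\mathcal E^{\Psi,i}_t=P_tj_i(0)+\sum_l\nabla^i_l\Psi_{il}(m_t).
\]
It changes sign under the inversion $x\mapsto e_i-x$. Put $T_n=T_0^{(1+\theta)^n}$. Let $n(t)=0$ for $t<T_1$, and otherwise let $n(t)$ be determined by $T_{n(t)}\le t<T_{n(t)+1}$.

\begin{proposition}{\bf [Stability and consistency]}\label{p.ind}
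There are admissible $\Psi_n$, with $\Psi_0(\rho)=\rho I$ and
\begin{equation}\label{Psi}
\|\Psi_n-\Psi_{n-1}\|_{C^6(\R)}\le T_{n-1}^{-3\alpha/2},\qquad\|\Psi_n\|_{C^K([0,1])}\le T_n^{K\sqrt\delta},
\end{equation}
such that for all $t\ge0$:
\begin{itemize}
\item[\rm(H1)] $[P_tF]_\lambda\le h_t*[F]_\lambda$ for all $F$ and all $\lambda\ge(1+t)^\delta$;
\item[\rm(H2)] $\|m_t(e_i)-m_t(0)\|\le2C_1(1+t)^{-1/2}$ and $\|\mathcal E_t^{\Psi_{n(t)},i}\|\le(1+t)^{-1/2-2\alpha}$ for all $i$.
\end{itemize}
\end{proposition}

The proof ends in Section~\ref{ss.close}. We pass from $[0,t-1]$ to time $t$, first for (H1) and then for (H2).

Let $X^z$ be the average of $\eta$ over the box $z+[0,\varrho)^d$ of integer side $\varrho\ge1$. Let $\bar\pi_t(x,z)$ be the average of $\pi_t(x,\cdot)$ over this box, for the initial datum $\tilde\eta$.

\begin{lemma}{\bf [Consequences]}\label{l.cons}
Suppose that {\rm(H1)} and {\rm(H2)} hold on $[0,t]$, and define $\Phi$ with any $\Psi_n$, $n\ge n(t)$, constructed so far. Then, uniformly in the initial configuration and in $\varrho$:
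\begin{itemize}
\item[(a)] $|m_t(x)(v)-\Phi_tv(x)|\lesssim(1+t)^{-\alpha}$ for every profile $v$.
\item[(b)] Put $M_u=P_uX^z(\eta_{t-u})$. For $0\le u\le u'\le t$ and $0<y\le1$,
\[
\P\big(|M_u-M_{u'}|>y\bigm|\mathcal F_{t-u'}\big)\le2\exp\big(-cy^2(\varrho^2+u)^{7/5}\big).
\]
This part uses only {\rm(H1)}.
\item[(c)] For $t\ge1$, $\sum_x|\partial_xP_tX^z(\eta)-\bar\pi_t(x,z)|\lesssim t^{-\alpha/3}$, and $\|D^kP_tX^z\|\lesssim t^{\delta(k-3/2)}$ for $2\le k\le K/4$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $\partial_sm_s(x)=\sum_iP_s[j_i(x-e_i)-j_i(x)]$. When a lattice difference is moved onto $\chi$, it becomes a derivative of an average of translates of $\chi$. Hence $\tilde m$ solves the equation in Lemma~\ref{l.pde}(d). Here $-g$ interpolates the translates of $\mathcal E_s^{\Psi_n}$, and $f$ is the difference between an interpolation of $\Psi_n(m_s)$ and $\Psi_n(\tilde m_s)$. The required bounds follow from (H2) and from $\|\Psi_n-\Psi_{n(s)}\|_{C^1}\lesssim(1+s)^{-\alpha}$. This proves (a) for configurations. For a profile, average over the product measure and use Lemma~\ref{l.pde}(c) with $\varrho\asymp t^{1/4}$.

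(b) By (H1) with $\lambda=(1+u)^\delta$, for $k\le K$,
\begin{equation}\label{jets}
\sum_{B\ni y,\ |B|=k}\|\partial_BP_uX^z\|\le(1+u)^{\delta(k-1)}\varrho^{-d}\sum_{x\in z+[0,\varrho)^d}h_u(y-x).
\end{equation}
For $k=1$ the right-hand side has sum $\lesssim(1+u)^\kappa$ and maximum $\lesssim(1+u)^\kappa(\varrho^2+u)^{-5/2}$. So the martingale that leads from $M_{u'}$ to $M_u$ has predictable quadratic variation and jumps $\lesssim(\varrho^2+u)^{-7/5}$. Now apply Freedman's inequality \cite{Fre}: a martingale with predictable quadratic variation at most $V$ and jumps at most $J$ deviates by $y$ with probability at most $2\exp(-y^2/2(V+Jy))$.

(c) Let $f$ be $P_tX^z$ along a segment of profiles, and let $f_0$ be the box average of $\Phi_t$ along the same segment. Then $\|f-f_0\|\lesssim t^{-\alpha}$, $\|f_0''\|\lesssim1$ and $\|f^{(k)}\|\lesssim t^{\delta k}$ for $1\le k\le K$. Inequality \eqref{LK} with $n=2$ gives $\|f'-f_0'\|\lesssim t^{\delta-\alpha/2}$. Replacing $\int\chi(y-x)\bar\pi_t(y,z)\,\dd y$ by $\bar\pi_t(x,z)$ costs $O(t^{-1/2})$ in $\ell^1$, and the first claim follows. On $[0,t^{-\delta}]$, $f$ is within $O(t^{-2\delta})$ of an affine function. Rescaling this interval and using \eqref{LK} with $n=K$, we get $|f^{(k)}(0)|\lesssim t^{\delta k-2\delta(1-k/K)}$ for $k\ge2$.
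\end{proof}

In particular, for a box of side at least $(\log\sigma)^{2/5}$, a fixed deviation of the density from its mean has negligible probability at scale $\sigma$.

\subsection{Short times}\label{ss.short}

Construct the process from stirring at rate $1$ and additional exchanges at rates $c_b-1$. Let $A(v)$ be the image of a set $A$ under the stirring alone, up to time $v$. Write $B^b$ for the image of $B$ under the transposition of $b$. We have $\partial_B\nabla_bf(\eta)=\partial_{B^b}f(\eta^b)-\partial_Bf(\eta)$, which is the self-duality of stirring.

The commutator of $\partial_B$ with $(c_b-1)\nabla_b$ vanishes unless $B$ meets $U_b$. In that case its value on $f$ is at most $C\epsilon\sum_{B'}\|\partial_{B'}f\|$, where the sum is over the sets with
\begin{equation}\label{loc}
B'\setminus U_b=B\setminus U_b,\qquad1\le|B'\cap U_b|\le|B\cap U_b| .
\end{equation}
Write $B\to B'$ if \eqref{loc} holds for some $b$. This relation has bounded in- and out-degrees on sets of size at most $K$. Duhamel's formula gives, for $\tau\le t$,
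\begin{equation}\label{duh}
|\partial_AP_tF(\eta)|\le\E_\eta\big|\partial_{A(\tau)}P_{t-\tau}F(\eta_\tau)\big|+C\epsilon\int_0^\tau\dd v\ \E\sum_{B'\colon A(v)\to B'}\|\partial_{B'}P_{t-v}F\| .
\end{equation}
For a function $f\ge0$ on sets put $\hat f(x)=\sum_{A\ni x,\,|A|\le K}\lambda^{1-|A|}f(A)$. Stirring is a random permutation, so the transform of $A\mapsto\E f(A(v))$ is $q_v*\hat f$.

Take $\tau=t$ in \eqref{duh}, iterate, and then transform. The iteration converges because $\|\partial_BP_vF\|\le2^K\|F\|$. For $t\le T_1$ and all $\lambda\ge1$ we obtain $[P_tF]_\lambda\le(q_t+C_{T_1}\epsilon\,\ee^{-|\cdot|})*[F]_\lambda$. This gives (H1) on $[0,T_1]$. Hypothesis (H2) holds for $t<T_1$ because $\|\mathcal E_t^{\Psi_0,i}\|\le\epsilon$ and $\|m_t-q_t*\eta\|\le C\epsilon t$.

\section{The tangent flow}\label{s.flow}

Section~\ref{ss.con} constructs a linear flow, driven by $(\eta_t)$, that represents the derivatives of $P_tF$. Section~\ref{ss.mom} bounds this flow in terms of the derivatives of $P_tX^z$ alone. Section~\ref{ss.high} uses the bound to improve \eqref{jets} for $k\ge2$.

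\subsection{Construction}\label{ss.con}

\begin{lemma}{\bf [Commutation]}\label{l.id}
Suppose that the sites of $B\cap U_b$ are all empty in $\eta$. Then $\partial_B(c_b\nabla_bf)(\eta)=\mathcal L_bZ(B,\eta)$ for $Z(B,\eta)=\partial_Bf(\eta)$, where
\[
\mathcal L_bZ(B,\eta)=c_b(\eta)\big[Z(B^b,\eta^b)-Z(B,\eta)\big]+\sum_{B'}\big[\vartheta_b(B,B')Z(B',\eta^b)+\vartheta'_b(B,B')Z(B',\eta)\big].
\]
The coefficients are $O(\epsilon)$, vanish unless \eqref{loc} holds, and otherwise depend only on the restrictions of $B,B',\eta$ to $U_b$. In each term the sites of $B'\cap U_b$ are empty in the configuration that appears, and $\vartheta_b=0$ if $\eta^b=\eta$. Finally,
\begin{equation}\label{mass}
\sum_{|B'|=|B|}\vartheta_b(B,B')=\sum_{|B'|=|B|}\vartheta'_b(B,B')=0 .
\end{equation}
The same statement holds with ``occupied'' in place of ``empty''.
\end{lemma}

\begin{proof}
Replacing $f$ by $\partial_{B\setminus U_b}f$, we may assume $\emptyset\ne B\subset U_b$. For $S\subset B$ let $\eta+S$ be $\eta$ with $S$ filled, and put $\Delta_S=\partial_{S^b}f(\eta^b)-\partial_Sf(\eta)$. Since $f(\eta+S)=\sum_{S'\subset S}\partial_{S'}f(\eta)$,
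\[
\partial_B(c_b\nabla_bf)(\eta)-c_b(\eta)\Delta_B=\sum_{S\subset B}(-1)^{|B\setminus S|}\big[c_b(\eta+S)-c_b(\eta)\big]\sum_{S'\subset S}\Delta_{S'} .
\]
If $\eta^b=\eta$, then $\Delta_\emptyset=0$ and this has the required form.

Otherwise let $b=\{y,z\}$ with $\eta(y)=1$ and $\eta(z)=0$. Filling $z$ in $\eta$ and filling $y$ in $\eta^b$ give the same configuration, so
\[
\Delta_S=\partial_{S\cup\{z\}}f(\eta)-\partial_{S\cup\{y\}}f(\eta^b)\qquad\text{if }S\cap b=\emptyset .
\]
Pick $x\in B$, with $x=z$ if $z\in B$. Write $\Delta_B=(\Delta_B+\Delta_{B\setminus\{x\}})-\Delta_{B\setminus\{x\}}$, and apply the last identity to the second term in the bracket. The bracket then satisfies \eqref{mass}. If $|B|=1$, nothing else remains. If $|B|\ge2$, apply the identity to $\Delta_\emptyset$ as well, so that all remaining terms have order between $1$ and $|B|-1$. For occupied sites, interchange particles and holes.
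\end{proof}

Suppose that each connected component of some region is assigned a \emph{type} in $\{0,1\}$. A site of the region is \emph{active} if its occupation equals the type. A \emph{tangent vector} at $\eta$ is a function $w$ on non-empty sets of at most $K$ active sites. It acts by
\[
\langle w,G\rangle_\eta=\sum_Bw(B)\,\partial_BG(\eta).
\]
It has \emph{order} $k$ if it is supported on sets of size $k$. In that case we also regard it as a signed measure on unordered $k$-tuples in $\R^d$.

The \emph{tangent flow} is defined as follows. Between jumps of $\eta_t$,
\[
\dot w(B')=\sum_{b\colon\eta^b=\eta}c_b\big[w(B'^b)-w(B')\big]+\sum_{b,B}w(B)\vartheta_b'(B,B').
\]
When $\eta$ jumps to $\eta^b\ne\eta$, $w(B')$ is replaced by $w(B'^b)+c_b^{-1}\sum_Bw(B)\vartheta_b(B,B')$. For any $Z$, the drift of $\sum_Bw_t(B)Z(B,\eta_t)$ is then $\sum_{b,B}w_t(B)\mathcal L_bZ(B,\eta_t)$. In particular, $\langle w_t,P_{\sigma-t}G\rangle_{\eta_t}$ has zero drift. We shall only use a version of the flow that is confined to a finite region.

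\subsection{A moment bound}\label{ss.mom}

For $z=(z_1,\dots,z_j)$ put $|z|=j$ and
\[
Z^z_u(B,\eta)=\sum_{(B_1,\dots,B_j)}\prod_{i=1}^j\partial_{B_i}P_uX^{z_i}(\eta),
\]
where the sum runs over the ordered partitions of $B$ into non-empty sets. The boxes have side $\varrho=r$ unless stated otherwise.

\begin{definition}{\bf [Good configurations]}
Given a scale $\sigma$, fix an integer $\varrho_*$ between $(\log\sigma)^{2/5}$ and $\zeta^{-1}(\log\sigma)^{2/5}$. A configuration is \emph{good} in a region with assigned types if at least a quarter of the sites are active in every box of side $\varrho_*$ inside the region.\hfill$\spadesuit$
\end{definition}

\begin{proposition}{\bf [Propagation of tangent vectors]}\label{p.step}
Let $\sigma\ge\tau_0^{\zeta/4}$ and suppose that {\rm(H1)}, {\rm(H2)} hold on $[0,\sigma]$. Let $\lambda\ge\sigma^{\delta(1+\gamma)}$, $1\le\Lambda\le\min(\lambda,\sigma^{1/\zeta})$ and $k\le K$. Put $\varpi_k=1$ and $\varpi_j=\Lambda\lambda^{j-k}$ for $j<k$. Let $\Gamma\subset\Z^d$ with $|\Gamma|\le\sigma^d$, and let $\eta$ be good in the $\sigma^{1/2+2\sqrt\kappa}$-neighbourhood $\Gamma^+$ of $\Gamma$. Let $w_0$ be a tangent vector at $\eta$ of order $k$, supported on subsets of $\Gamma$, with $|w_0|\le1$.

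Then there are a random tangent vector $w$ at $\eta_\sigma$ and an event $\Omega$ with $\P_\eta(\Omega^c)\le\sigma^{-1/\kappa}$ such that:
\begin{itemize}
\item[(a)] For every $G$,
\[
\Big|\langle w_0,P_\sigma G\rangle_\eta-\E_\eta\big[\langle w,G\rangle_{\eta_\sigma};\Omega\big]\Big|\le\sigma^{-1/\kappa}\sum_B\lambda^{k-|B|}\Big(\|\partial_BG\|+\int_0^\sigma\|\partial_BP_vG\|\,\dd v\Big).
\]
The sum and the support of $w$ are restricted to the sets $B\subset\Gamma^+$ with $|B|\le k$ that meet the same components of $\Gamma^+$ as some set in the support of $w_0$.
\item[(b)] On $\Omega$, for all $B$,
\[
\varpi_{|B|}|w(B)|\le\sigma^{C\kappa}\Big(\sigma^{-1/5}+\sup_{\sigma/2\le u\le\sigma}\ \sup_{|z|\le k}\ \varpi_{|z|}\Big|\sum_Aw_0(A)Z_u^z(A,\eta)\Big|\Big).
\]
\item[(c)] On $\Omega$, the total masses of $w_0$ and of the order-$k$ part $w^{(k)}$ of $w$ differ by at most $\sigma^{-1/\kappa}$. The masses that $w^{(k)}$ and $w_0\pi_\sigma^{\otimes k}$ give to a product of boxes of side $\varrho=\lceil\sigma^{1/4}\rceil$ differ by at most $\varrho^{dk}\sigma^{-\alpha/4}$.
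\end{itemize}
\end{proposition}

\begin{proof}
The idea is that dissipation makes $w_t$ nearly constant on the active sites of a box, while its box averages are nearly deterministic. Below, $o(1)$ denotes a quantity that can be made arbitrarily small, for fixed $r$, by taking $\tau_0$ large and $\epsilon$ small.

\step{Step 1: Localisation.}
Put
\[
\ell=\sigma^{1/2+\sqrt\kappa},\qquad\omega(B)=\exp\Big(\max_{y\in B}\dist(y,\Gamma)/\ell\Big),\qquad\mathsf a(B)=\omega(B)\,\ee^{-(\log\sigma)^2}.
\]
We use the same notation for tuples. Run the tangent flow with the additional damping term $-\mathsf a(B)w(B)$, and delete whatever is sent to a set with $\mathsf a>1$. The result $w_t$ is finite-dimensional and stays at distance at least $\ell$ from the complement of $\Gamma^+$. Put $w=w_\sigma$. The claim about its support follows from \eqref{loc}.

We estimate
\[
N(t)=\E\sum_B|W(t,B)w_t(B)|^p,\qquad\mathcal I=\int_0^\sigma N(t)\,\dd t,
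\]
first with the weight $W_1$ and then with the weight $W_2$, where
\[
W_1(t,B)=\omega(B)\lambda^{|B|-k},\qquad W_2(t,B)=\sigma^{(t/\sigma-1)/2}\,\varpi_{|B|}.
\]
By convexity, $W_2(t,B)\le(1+u)^{1/2}W_2(t-u,B)$ for $u\le t\le\sigma$. In both weights the factor that depends on $|B|$ is non-decreasing. The other factor has logarithmic derivative $o(1)$ in time and changes by a factor $1+o(1)$ under $B\to B'$.

\step{Step 2: Dissipation.}
Let $B^{xy}=(B\setminus\{x\})\cup\{y\}$, and define
\[
Q_n(t)=\E\sum_{B\colon\mathsf a(B)\le1}\ \sum_{x\in B}\ \sum_{\substack{y\notin B\text{ active}\\|x-y|_1\le n}}W(t,B)^p\,|w_t(B^{xy})-w_t(B)|^p,
\]
where $B$ runs over active sets. Let $Q_\partial$ be the part of $N$ that comes from sets with $\mathsf a\ge\frac12$. The terms of the flow without $\vartheta,\vartheta'$ are permutations and symmetric averaging. Hence $N'\le-c(Q_1+Q_\partial)+o(1)N$, and
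\begin{equation}\label{en}
\sup_{t\le\sigma}N(t)+\int_0^\sigma(Q_1+Q_\partial)\lesssim N(0)+o(1)\mathcal I .
\end{equation}
Next we claim that
\[
Q_n'\ge Q_{n+1}-C_n\big(Q_n+Q_\partial+Q_n^{1-1/p}N^{1/p}\big)-o(1)N .
\]
Indeed, each summand of $Q_n$ is affected by boundedly many bonds. The continuous part of the flow gives the term $Q_n^{1-1/p}N^{1/p}$ by H\"older's inequality. The coefficients $\vartheta$ and the weights give $o(1)N$, and the deletions give $Q_\partial$. Apart from these, a jump only moves the triple $(B,x,y)$, so the losses are at most $C_nQ_n$.

For the gain, take a summand with $|x-y|_1=n+1$ and a neighbour $x'$ of $x$ that is closer to $y$. If $x'$ is not active, the exchange of $x$ and $x'$ has rate at least $1$ and turns the summand into one of $Q_n$. If $x'$ is active, then $B^{xy}$ is reached from $B$ by the moves $x\to x'$ and $x'\to y$ in a suitable order. So these summands add up to at most $C_n(Q_n+Q_\partial)$. This proves the claim.

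Integrate the claim, and use $Q_n(\sigma)\le C_nN(\sigma)$, \eqref{en} and Young's inequality. By induction on $n$, for every fixed $n$ and $\upsilon>0$,
\begin{equation}\label{Qn}
\int_0^\sigma Q_n\le C_{n,\upsilon}N(0)+(\upsilon+o(1))\,\mathcal I .
\end{equation}

Call $B$ \emph{rich} at time $t$ if at least $\frac18$ of the sites of $y+[0,r)^d$ are active for each $y\in B$. Put
\[
V^z(t)=\sum_Bw_t(B)Z_0^z(B,\eta_t)=r^{-d|z|}\sum_{x_i\in z_i+[0,r)^d\text{ distinct}}w_t(\{x_1,\dots,x_{|z|}\}).
\]
Suppose that $z$ enumerates a rich active set $B$. Then the last sum contains at least $(r^d/16)^{|z|}$ active tuples. Each of them is reached from $B$ by at most $K$ moves $x\to y$ of length at most $Kdr$. So $|w_t(B)|$ is at most $16^K|V^z(t)|$ plus differences that occur in $Q_{Kdr}$ and terms that occur in $Q_\partial$. By \eqref{en} and \eqref{Qn}, the rich sets contribute to $\mathcal I$ at most
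\begin{equation}\label{rich}
C\,\E\int_0^\sigma\sum_{z\colon\mathsf a(z)\le1}|W(t,z)V^z(t)|^p\,\dd t+C_rN(0)+\tfrac18\mathcal I ,
\end{equation}
where $C$ does not depend on $r$.

\step{Step 3: Sets that are not rich.}
Let $Y_v(B,B')$ be the value at $B'$, after time $v$, of the flow started from the indicator of $B$. For every initial configuration, the derivative of $\E|Y_v(B,B')|^{2p}$ is at most $C\sum_{B''\to B'}\E|Y_v(B,B'')|^{2p}$. Therefore $\|Y_v(B,B')\|_{L^{2p}}\le\ee^{Cv-C'n}$, where $n$ is the number of steps from $B$ to $B'$, and $C'$ can be made as large as we like by increasing $C$. With either weight, these bounds have row and column sums at most $C\ee^{Cv}$. In particular, the times $t\le(\log\sigma)^{9/10}$ contribute at most $\sigma^\kappa N(0)$ to $\mathcal I$.

For larger $t$, goodness, Lemma~\ref{l.cons}(a) and Lemma~\ref{l.pde}(c) show that the expected active fraction of $y+[0,r)^d$ is at least $\frac15$. Put $u_0=0$ and $u_j=2^{j-1}\wedge t$. If the actual fraction is below $\frac18$, then the martingale in Lemma~\ref{l.cons}(b) satisfies $|M_{u_j}-M_{u_{j+1}}|>\frac1{30}(j+1)^{-2}$ for some $j$ with $u_j<t$. Condition on $\mathcal F_{t-u_{j+1}}$, express $w_t$ through $w_{t-u_{j+1}}$, and use the inequalities of H\"older and Minkowski and the Schur test. The sets that are not rich contribute at most $C\varsigma_r^p\,\mathcal I+CN(0)$, where
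\[
\varsigma_r=\sum_{j\ge0}\exp\Big(C2^j-c\,(j+1)^{-4}(r^2+2^j)^{7/5}\Big).
\]
The term $CN(0)$ accounts for the case $u_{j+1}=t$. Since $\varsigma_r\to0$ as $r\to\infty$, we may assume that $C\varsigma_r^p\le\frac18$.

\step{Step 4: Box averages.}
In this step the side $\varrho$ is $r$ or $\lceil\sigma^{1/4}\rceil$. Fix $t$ and $z$, put $u=t-v$, and consider the process
\begin{equation}\label{proc}
v\mapsto\sum_Bw_v(B)Z^z_u(B,\eta_v),\qquad0\le v\le t .
\end{equation}
It starts at $V_0^z(t):=\sum_Bw_0(B)Z^z_t(B,\eta)$ and ends at $V^z(t)$. We deal with damping and deletion in Step 5. The rest of the drift is $\sum_{b,B}w_v(B)\mathcal R_b(B)$, where
\[
\mathcal R_b(B)=\mathcal L_bZ^z_u(B,\cdot)-\sum_{(B_1,\dots,B_{|z|})}\sum_i\partial_{B_i}(c_b\nabla_bP_uX^{z_i})\prod_{l\ne i}\partial_{B_l}P_uX^{z_l}.
\]
Call a factor \emph{marked} if its set meets $U_b$ or if $\nabla_b$ acts on it. A marked factor with set $S$ is bounded by $\sum_{y\in U_b}\|\partial_{S\cup\{y\}}P_uX^{z_i}\|$.

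We claim that $\mathcal R_b(B)$ is a bounded combination of products with at least two marked factors. If $B\cap U_b=\emptyset$, this is the product rule for $\nabla_b$. Otherwise, consider first the partitions in which a single block $i$ contains all the points in $U_b$, with the assignment of the points outside $U_b$ fixed. By Lemma~\ref{l.id}, $\mathcal L_b$ acting on that block produces the $i$-th term of the subtracted sum, except that the other factors may be evaluated at $\eta^b$. The resulting differences mark a second factor, and so do the subtracted terms with index different from $i$. In all other partitions, two blocks meet $U_b$. This proves the claim.

Similarly, the jump of \eqref{proc} at $b$ is $\sum_Bw_v(B)\mathcal J_b(B)$, where $\mathcal J_b(B)$ is a bounded combination of products with at least one marked factor. In all these products the sets $S_1,\dots,S_{|z|}$ are non-empty, form a partition of $B$ outside $U_b$, and satisfy $\sum_i|S_i|\le|B|$.

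Write $|S|_\infty=\max_{x\in S}|x|$. The ratio $W(t,z)/W(v,B)$ is at most
\[
C(1+u)^{1/2}\prod_i\lambda^{1-|S_i|}\ee^{|S_i-z_i|_\infty/\ell},
\]
provided that for one $i$ we replace $\lambda^{1-|S_i|}$ by $1\wedge\lambda^{2-|S_i|}$. This replacement pays for $\Lambda\le\lambda$. By \eqref{jets}, the sets with $|S_i-z_i|_\infty>\ell$ contribute negligibly. An unmarked weighted factor has sum $\lesssim(1+u)^\kappa$, or $\lesssim(1+u)^{2\delta}$ after the replacement. For the marked factors put
\[
g_u(y)=\sum_{1\le|S|\le K}(1\wedge\lambda^{2-|S|})\,\ee^{|S|_\infty/\ell}\,\|\partial_{S\cup\{y\}}P_uX^0\| .
\]
Then
\begin{equation}\label{gu}
\sum_yg_u(y)\lesssim(1+u)^{3\delta},\qquad\sup_yg_u(y)\lesssim(1+u)^{3\delta}(\varrho^2+u)^{-5/2}.
\end{equation}
For $|S\cup\{y\}|\le K$ this follows from \eqref{jets}. The terms of order $K+1$ are not covered by (H1), and here we use that $K$ is large. Since $\|\partial_{S\cup\{y\}}f\|\le2\|\partial_Sf\|$, for each $y$ they add up to at most
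\[
C\lambda^{2-K}\sigma^{\delta(K-1)+\kappa}\le C\sigma^{\delta+\kappa-\gamma\delta(K-2)}\le\sigma^{-3d}.
\]
Their sum over $|y|>\sigma$ is negligible, as we see by bounding each derivative by $2^K$ times the first derivative at its farthest point. This proves \eqref{gu}.

Put $\bar w=W(v,\cdot)|w_v|$. From \eqref{gu}, and from the Cauchy--Schwarz inequality in $B$ for the jumps, we obtain deterministic kernels $\mathcal K_u\ge0$ with
\begin{align*}
W(t,z)\Big|\sum_{b,B}w_v(B)\mathcal R_b(B)\Big|&\le(1+u)^{1/2}\sum_B\mathcal K_u(z,B)\,\bar w(B),\\
W(t,z)^2\sum_b\Big|\sum_Bw_v(B)\mathcal J_b(B)\Big|^2&\le(1+u)\sum_B\mathcal K_u(z,B)\,\bar w(B)^2 .
\end{align*}
Each row sum of $\mathcal K_u$ contains a sum over $b$ of a product of two translates of $g_u$, and is therefore $\lesssim(\varrho^2+u)^{-2.45}$. By translation invariance, summing a factor over $z_i$ is bounded by summing it over its set, so the column sums are $\lesssim1+u$. By the Schur test, $\mathcal K_u$ has norm $\lesssim(\varrho^2+u)^{-12/5}$ on $\ell^p$ and on $\ell^{p/2}$.

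We use Kunita's inequality \cite[Theorem 4.4.23]{A}. For a martingale with predictable jumps $H_b$ that occur at bounded rates, it bounds the $p$-th moment by $C\E(\int\sum_bH_b^2)^{p/2}+C\E\int\sum_b|H_b|^p$. Note that $\int_0^\infty(1+u)(\varrho^2+u)^{-12/5}\dd u\lesssim\varrho^{-4/5}$. By Minkowski's inequality, the part $\Xi^z(t)$ of $V^z(t)-V_0^z(t)$ considered so far satisfies
\begin{equation}\label{err}
\E\int_0^\sigma\sum_z|W\Xi^z|^p\,\dd t\lesssim\varrho^{-p/3}\,\mathcal I,\qquad
\E\sum_z|W\Xi^z|^p(\sigma)\lesssim\varrho^{-p/3}\sup_{t\le\sigma}N(t).
\end{equation}

\step{Step 5: Conclusion.}
Take $W=W_1$ and $\varrho=r$, and multiply \eqref{proc} by $\ee^{-\mathsf a(z)u}$. This does not affect \eqref{err}. The damping now produces the drift
\[
\ee^{-\mathsf a(z)u}\sum_B\big(\mathsf a(z)-\mathsf a(B)\big)w_v(B)Z_u^z(B,\eta_v).
\]
We have $\mathsf a(z)\ee^{-\mathsf a(z)u}\lesssim(1+u)^{-1}$ and $|\log\mathsf a(B)-\log\mathsf a(z)|\le\max_i|B_i-z_i|_\infty/\ell$. By \eqref{jets}, the corresponding weighted kernel has row and column sums $\lesssim(1+u)^{C\kappa-1}(r+\sqrt u)/\ell$. Their integral over $[0,\sigma]$ is $o(1)$.

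Deleted terms come from sets with $\mathsf a\ge\frac12$. Either $\mathsf a(z)\ge\frac1{10}$, in which case $\ee^{-\mathsf a(z)u}$ makes the kernels integrable in $u$, or the kernels are negligible. So the deletions add at most $C\int Q_\partial+o(1)\mathcal I$ to the first bound in \eqref{err}.

Combining this with \eqref{en}, \eqref{rich} and Step 3, we can absorb $\mathcal I$ and obtain
\begin{equation}\label{main}
\sup_{t\le\sigma}N(t)\lesssim\sigma^\kappa N(0)+\int_0^\sigma\sum_{z\colon\mathsf a(z)\le1}|W(t,z)V^z_0(t)|^p\,\dd t .
\end{equation}
All sums have polynomially many terms and $1/p\ll\kappa$. For $W_1$, \eqref{jets} therefore gives $\sup_tN(t)^{1/p}\le\sigma^{C\kappa}$. Since $\mathsf a=\omega\,\ee^{-(\log\sigma)^2}$, the total mass lost by damping and deletion, weighted by $\lambda^{|B|-k}$, is negligible in $L^p$.

Now take $W=W_2$. As $\Lambda\le\sigma^{1/\zeta}$, damping and deletion change \eqref{proc} negligibly, so \eqref{main} holds again up to a negligible term. Here $N(0)^{1/p}\le\sigma^{\kappa-1/2}$. For $t\le\sigma/2$, \eqref{jets} gives $W_2|V_0^z(t)|\le\sigma^{2\delta-1/4}$. Markov's inequality, with an extra factor $\sigma^\kappa$, yields (b) outside an event of probability $\sigma^{-\kappa p}$.

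The first part of (c) follows from \eqref{mass} and the bound on the lost mass. For the second part, use the second bound in \eqref{err} with $W_1$, $|z|=k$ and $\varrho=\lceil\sigma^{1/4}\rceil$, and then replace each $\partial_xP_\sigma X^{z_i}$ by $\bar\pi_\sigma(x,z_i)$ using Lemma~\ref{l.cons}(c). Again the exceptional event has probability $O(\sigma^{-\kappa p})$.

Finally, $\langle w_t,P_{\sigma-t}G\rangle_{\eta_t}$ is a martingale up to the lost mass. The contribution of $\Omega^c$ is bounded by H\"older's inequality and the estimate for $W_1$. This proves (a).
\end{proof}

\subsection{Higher derivatives of the density}\label{ss.high}

\begin{lemma}{\bf [Gain for higher derivatives]}\label{l.high}
Let $s\ge\sqrt{\tau_0}$ and $\lambda\ge s^{\delta(1+\gamma)}$, and suppose that {\rm(H1)}, {\rm(H2)} hold on $[0,s]$. Let $\eta$ be good, with $\varrho_*=\lceil(\log s)^{2/5}\rceil$, in the ball of radius $s^{1/2+3\sqrt\kappa}$ around $z$. Then, for $u\le s$ and $2\le k\le K$,
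\[
\sum_{B\text{ active},\ |B|=k}|\partial_BP_uX^z(\eta)|\le s^{-5\gamma}\lambda^{k-1}.
\]
\end{lemma}

\begin{proof}
If $u\le s^{1/2}$ or $k\ge1+6/\delta$, this follows from \eqref{jets}. Otherwise put $\sigma=u^{1-\beta}$ and divide $\Z^d$ into cells of side $\lceil\sigma^{1/2-\beta}\rceil$. Let $\Gamma$ be the union of the cells within distance $u^{1/2+\kappa}$ of $z$. Up to a negligible term, the sum equals $\langle w_0,P_uX^z\rangle_\eta$, where $w_0=\pm1$ on the active $k$-subsets of $\Gamma$.

Put two such subsets in the same class if they have the same number of points in each cell, and let $w_0'$ be the average of $w_0$ over each class. There are at most $u^{C\beta}$ classes. The sum of $\partial_BP_uX^z$ over a class is a bounded multiple of $D^kP_uX^z(\eta)$ evaluated at indicator functions. By Lemma~\ref{l.cons}(c),
\[
|\langle w_0',P_uX^z\rangle_\eta|\lesssim u^{C\beta-\delta/2}\lambda^{k-1}.
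\]
Apply Proposition~\ref{p.step} to $\frac12(w_0-w_0')$ with $\Lambda=1$ and $G=P_{u-\sigma}X^z$. In part (b), the tuples of length less than $k$ give at most $\sigma^{\delta+C\kappa}/\lambda\le u^{C\kappa-\beta\delta}$, by \eqref{jets}. For tuples of length $k$, replace the first derivatives by $\bar\pi$. Since $w_0-w_0'$ sums to zero on each class, the gradient bound in Lemma~\ref{l.pde}(b) shows that these tuples give $O(\sigma^{-\alpha/4}+\sigma^{-\beta})$. Hence $|w(B)|\le u^{-\beta\delta/2}\lambda^{k-|B|}$ on $\Omega$. By part (a) and \eqref{jets},
\[
|\langle w_0-w_0',P_uX^z\rangle_\eta|\lesssim u^{-\beta\delta/3}\lambda^{k-1}.
\]
The lemma follows because $u\ge s^{1/2}$ and $\gamma\ll\beta\ll\delta$.
\end{proof}

\section{Switching between particles and holes}\label{s.switch}

Proposition~\ref{p.step} needs many active sites, and no single type provides them for all initial configurations. However, $\partial_AG$ does not depend on the sites in $A$, so we may make these sites active for whichever type is locally in the majority. Section~\ref{ss.win} shows that, over one time window, the signed flow can then be replaced by a probability kernel. Section~\ref{ss.H1} concatenates the windows. Throughout, $t\ge T_1$, and (H1), (H2) hold on $[0,t-1]$.

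\subsection{One window}\label{ss.win}

Let $\sqrt{\tau_0}\le s\le t/4$ and $\varrho_*=\lceil(\log s)^{2/5}\rceil$. Put $\sigma_J=s$ and $\sigma_{j-1}=\sigma_j^{1-\zeta}$, where $J=J(\zeta)$ is such that $s^{\zeta/2}\le\sigma_0\le s^\zeta$. Let $t_j=\sigma_0+\dots+\sigma_{j-1}$ and $S=t_{J+1}\in[s,2s]$.

\begin{definition}{\bf [Calm pairs and the switching move]}\label{d.move}
Let $|A|=k\le K$. The pair $(A,\eta)$ is \emph{calm} at scale $s$ if, for each $x\in A$, the densities of all boxes of side $\varrho_*$ within distance $s^{1/2+\zeta}$ of $x$ differ by at most $\frac1{10}$. From a calm pair we move as follows.
\begin{itemize}
\item[i)] Give each component of the $s^{1/2+4\sqrt\kappa}$-neighbourhood of $A$ the majority type of one of its boxes. Change $\eta$ on $A$ so that $A$ is active.
\item[ii)] Run the process for time $S$. Given its path, let $k$ independent diffusions start from the points of $A$. During $[t_j,t_{j+1}]$ they use the generator in Lemma~\ref{l.pde}(b) for the initial datum $\tilde\eta_{t_j}$.
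\item[iii)] Divide $\Z^d$ into cells whose side is a multiple of $\varrho_*$ of order $s^{1/4}$. Form $A'$ by choosing distinct active sites, uniformly at random, from the cells that contain the final positions.
\end{itemize}
The move is killed, and contributes $0$ to expectations, if a diffusion ends farther than $s^{1/2+\kappa}$ from its starting point, or if $\eta_S$ is not good in the neighbourhood in i).\hfill$\spadesuit$
\end{definition}

\begin{lemma}{\bf [Domination by the move]}\label{l.win}
Let $\lambda\ge s^{\delta(1+\gamma)}$ and $G_v=P_{t'-v}F$, where $t'\ge3s$. There is a function $\mathfrak e\ge0$ on sets such that, for all calm pairs,
\[
|\partial_AG_0(\eta)|\le\E\big|\partial_{A'}G_S(\eta_S)\big|+\mathfrak e(A),
\]
and such that
\[
\hat{\mathfrak e}(x)\le s^{-2\gamma}\sup_{v\le3s}\ \sup_{|y-x|\le s^{1/2+\zeta}}[G_v]_\lambda(y).
\]
\end{lemma}

\begin{proof}
Call a term an \emph{error} if it is bounded by
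\begin{equation}\label{error}
s^{C\zeta-3\gamma}\,\sigma_j^{-dk/2}\sum_B\lambda^{k-|B|}\|\partial_BG_v\|
\end{equation}
for some fixed $j$ and $v\le3s$, or by a fixed average of such expressions over $v$. The sum is over the sets with $|B|\le k$ at Hausdorff distance at most $\sigma_j^{1/2+3\sqrt\kappa}$ from $A$. Given $B$, at most $\sigma_j^{d(k-1)/2+C\sqrt\kappa}$ sets $A\ni x$ of size $k$ are this close to $B$. Moreover, $B$ must contain one of $\sigma_j^{d/2+C\sqrt\kappa}$ sites near $x$. Hence a bounded number of errors satisfies the required bound on $\hat{\mathfrak e}$.

After step i), each box within distance $s^{1/2+\zeta}$ of $x\in A$ has a fraction at least $\frac13$ of sites of the type assigned to $x$. We use Lemma~\ref{l.cons}(a),(b) and Lemma~\ref{l.pde}(c). Except with negligible probability, $\eta_{t_0},\dots,\eta_{t_{J+1}}$ are good for this type within distance $\frac12s^{1/2+\zeta}$ of $x$.

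\step{Step 1: Spreading.}
Let $w_0$ be the indicator of $A$. At time $t_j$, apply Proposition~\ref{p.step} to $w_j/\|w_j\|$ with $\sigma=\sigma_j$ and $\Lambda=s^{3\gamma}$. For $\Gamma$ take the neighbourhood of $A$ of radius $\sum_{i<j}\sigma_i^{1/2+2\sqrt\kappa}$. Let $w$ be the output multiplied by $\|w_j\|$, and let $w_{j+1}$ be its order-$k$ part. We claim that
\begin{equation}\label{spread}
\varpi_{|B|}|w(B)|\le s^{C\zeta}\sigma_j^{-dk/2}.
\end{equation}
In Proposition~\ref{p.step}(b), a tuple with $|z|<k$ produces a factor of order at least $2$ in every product. By Lemma~\ref{l.high} it contributes at most $\Lambda s^{C\kappa-5\gamma}\|w_j\|\le s^{-\gamma}\|w_j\|$. (Factors whose set is not within distance $s^{1/2+\kappa}$ of $z_i$ are negligible.) For $j=0$, \eqref{spread} now follows from $\sigma_0\le s^\zeta$.

For $j\ge1$, by \eqref{jets} a tuple with $|z|=k$ contributes at most
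\[
\sigma_j^{C\kappa-dk/2}\sum_B|w_j(B)|\le s^{C\sqrt\kappa}(\sigma_{j-1}/\sigma_j)^{dk/2}\|w_j\| .
\]
The ratio $(\sigma_{j-1}/\sigma_j)^{dk/2}=\sigma_j^{-\zeta dk/2}$ exceeds $\sigma_j^{-1/5}+s^{-\gamma}$. So each step loses only a factor $s^{C\sqrt\kappa}$ against the scaling $\sigma_j^{-dk/2}$. Since $J$ depends only on $\zeta$, the total loss is at most $s^\zeta$, and \eqref{spread} follows.

By \eqref{spread} and the choice of $\Lambda$, the parts of $w$ of order less than $k$ give errors. So do the remainders in Proposition~\ref{p.step}(a) and the events where goodness fails. Thus, up to errors,
\begin{equation}\label{rep}
\partial_AG_0(\eta)=\E\big[\langle w_{J+1},G_S\rangle_{\eta_S};\Omega'\big],
\end{equation}
where $\Omega'$ is the event that no exceptional event has occurred.

\step{Step 2: Comparison with the diffusions.}
Let $\nu_j$ be the law of the $k$ diffusions at time $t_j$, given the path of the process. Let $\|\cdot\|_*$ be the norm dual to the symmetric functions $H$ with $|H|\le1$ and Lipschitz constant at most $s^{-1/2}$. By Lemma~\ref{l.pde}(b), the kernels $\pi^{\otimes k}_{\sigma_j}$ are uniformly bounded in this norm.

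To test $w_{j+1}-w_j\pi_{\sigma_j}^{\otimes k}$ against $H$, we may subtract $H(A)$, by the first part of Proposition~\ref{p.step}(c). Up to negligible tails, both measures live where $|H-H(A)|\le s^{C\sqrt\kappa}(\sigma_j/s)^{1/2}$. Replace $H$ by a constant on each product of boxes of side $\lceil\sigma_j^{1/4}\rceil$. Then use the second part of Proposition~\ref{p.step}(c), together with $\|w_j\|\le s^{C\zeta}\sigma_j^{-dk/2}$. This gives
\[
\|w_{j+1}-\nu_{j+1}\|_*\le C\|w_j-\nu_j\|_*+s^{C\zeta}(\sigma_j/s)^{1/2}\sigma_j^{-\alpha/4}.
\]
Let $\nu$ be the conditional law of $A'$. It is a tangent vector at $\eta_S$ with $\|\nu\|\lesssim s^{-dk/2}$ and $\|\nu-\nu_{J+1}\|_*\lesssim s^{-1/4}$. Since $w_0=\nu_0$, we get $\|w_{J+1}-\nu\|_*\le s^{-\alpha/5}$ on $\Omega'$.

\step{Step 3: Removing the difference.}
Apply Proposition~\ref{p.step} once more, to $w_{J+1}-\nu$, with $\sigma=s$, $\Lambda=1$ and $G=G_{S+s}$. Tuples with $|z|<k$ contribute at most $s^{C\zeta-5\gamma-dk/2}$, by Lemma~\ref{l.high}. For $|z|=k$ we replace the first derivatives by $\bar\pi$, and use Lemma~\ref{l.pde}(b) and Step 2. These tuples contribute $O(s^{-\alpha/5-dk/2})$. So the entire output gives an error, and $w_{J+1}$ may be replaced by $\nu$ in \eqref{rep}. Taking absolute values completes the proof.
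\end{proof}

\subsection{The derivative bound}\label{ss.H1}

\begin{proof}[Proof of {\rm(H1)} at time $t$]
Let $\lambda\ge(1+t)^\delta$. Put $s_i=\tau_i^{1/(1+\gamma)}$ and $\tau_{i+1}=\tau_i+S(s_i)$, starting from $\tau_0$ in \eqref{par}. Stop at the first index $n$ with $t-\tau_n\le t^{1-\gamma/2}$. For $i<n$ we have $\lambda\ge s_i^{\delta(1+\gamma)}$ and $s_i^{1+2\zeta}\le t-\tau_i$. By (H1) at earlier times, the function $\mathfrak e_i$ given by Lemma~\ref{l.win} for $t'=t-\tau_i$ and $s=s_i$ satisfies
\begin{equation}\label{ei}
\hat{\mathfrak e}_i\lesssim s_i^{-2\gamma}\,h_{t-\tau_i}*[F]_\lambda .
\end{equation}
Starting from $(A,\eta)$, define a Markov chain $(A_i,\eta_{\tau_i})$. Up to time $\tau_0$ use the dynamics of Section~\ref{ss.short}, so that $A_0=A(\tau_0)$. At time $\tau_i$ make the switching move at scale $s_i$ if the pair is calm, and stop otherwise. By \eqref{duh} and Lemma~\ref{l.win},
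\begin{equation}\label{chain}
\begin{aligned}
|\partial_AP_tF(\eta)|\le{}&\E\|\partial_{A_n}P_{t-\tau_n}F\|+\sum_{i<n}\E\,\mathfrak e_i(A_i)\\
&+\sum_{i<n}\E\big[\|\partial_{A_i}P_{t-\tau_i}F\|;\text{ stop at }\tau_i\big]+\mathfrak e'(A).
\end{aligned}
\end{equation}
Here $\mathfrak e'$ is the integral term in \eqref{duh}, and $\hat{\mathfrak e}'\lesssim\epsilon\tau_0\,h_t*[F]_\lambda$. For $v<1$ this uses $P_{t-v}=P_{1-v}P_{t-1}$.

\step{The law of $A_i$.}
Label the points. After time $\tau_0$, their positions are sums of martingales as in Lemma~\ref{l.bar} and of rounding errors, which total at most $\tau_i^{1/3}$ by time $\tau_i$. (If the chain is stopped or killed, continue the martingales as Brownian motions.) By Lemma~\ref{l.pde}(b), the transition probabilities of a move at scale $s$ are bounded by a product of factors $Cs^{-d/2}\ee^{-|x-y|^2/Cs}$. Use this for the last move, and use Lemma~\ref{l.bar} with $\varrho\asymp\sqrt{s_{i-1}}$ for the earlier ones. For $i\ge1$ we obtain
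\[
\P(A_i=B\mid A_0,\eta_{\tau_0})\le\sum_{\varphi}\prod_{x\in A_0}\mathsf g_i(x-\varphi(x)),\qquad
\mathsf g_i(x)=C\tau_i^{C\iota}(\tau_i-\tau_0)^{-d/2}\ee^{-|x|^2/C(\tau_i-\tau_0)},
\]
where $\varphi$ runs over the bijections $A_0\to B$. Put $\mathsf g_0=\mathbf 1_{\{0\}}$. For $f\ge0$, the transform of $A\mapsto\sup_\eta\E f(A_i)$ is then $\lesssim\tau_i^{C\iota}\,q_{\tau_0}*\mathsf g_i*\hat f$. Moreover,
\[
q_{\tau_0}*\mathsf g_i*h_{t-\tau_i}\lesssim\tau_i^{C\iota}\Big(\frac{t-\tau_i}t\Big)^\kappa h_t .
\]
To see this for $\tau_i\le t/2$, bound $h_{t-\tau_i}$ by $Ch_t$ and sum the other two kernels against $\ee^{|x|/\sqrt t}$. For $\tau_i>t/2$, bound $\mathsf g_i$ by $Ct^{C\iota-\kappa}h_t$ and sum the other two kernels in the same way.

Consequently, the first term in \eqref{chain} contributes at most $Ct^{C\iota-\gamma\kappa/2}\,h_t*[F]_\lambda$ to $[P_tF]_\lambda$. There are $O(s_i^\gamma)$ windows in $[\tau_i,2\tau_i]$. So by \eqref{ei} the second term contributes at most $C\tau_0^{-\gamma/2}\,h_t*[F]_\lambda$.

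\step{Stopping.}
Let $X^z$ have side $\lceil(\log s_i)^{2/5}\rceil$. Along the chain, $v\mapsto P_{\tau_i-v}X^z(\eta_v)$ is a martingale apart from the changes made in step i) of the moves. By \eqref{jets}, these changes total at most $C\sum_{l<i}(\tau_i-\tau_l)^{-2}\lesssim1/s_0$. The proof of Lemma~\ref{l.cons}(b) applies to the martingale part. So $X^z(\eta_{\tau_i})$ is within $\frac1{50}$ of $\Phi_{\tau_i}\eta(z)$, except with negligible probability at scale $\tau_i$.

By Lemma~\ref{l.pde}(a), $\Phi_{\tau_i}\eta$ oscillates by at most $\frac1{50}$ on balls of radius $s_i^{1/2+\zeta}$. The displacement of each labelled point, divided by $\sqrt{\tau_i}$, has bounded exponential moments of every order. A union bound over the boxes within distance $\tau_i$ of $A$ shows that stopping at $\tau_i$ has negligible probability. By the Cauchy--Schwarz inequality, $\P(A_i=B,\text{ stop at }\tau_i)$ is at most a negligible factor times $\sum_\varphi\prod_{x\in A}\ee^{-4|x-\varphi(x)|/\sqrt{\tau_i}}$. Convolving as before, we find that the third term in \eqref{chain} contributes at most $C\tau_0^{-1}h_t*[F]_\lambda$.

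By \eqref{par}, the four coefficients add up to less than $1$.
\end{proof}

\section{Fick's law and the stationary measures}\label{s.fick}

Section~\ref{ss.exp} expands the expectation of a quasi-local function in the macroscopic density and its gradient. Section~\ref{ss.close} applies the expansion to the error in Fick's law and completes the induction. Section~\ref{ss.proofs} deduces the theorems.

\subsection{Gradient expansion}\label{ss.exp}

\begin{lemma}{\bf [Gradient expansion]}\label{l.exp}
Let $T\ge T_0$ and $t\ge T^{1+\theta}$. Suppose that {\rm(H1)} holds on $[0,t]$ and {\rm(H2)} holds on $[0,t-1]$. Let $F$ satisfy $\|F\|\le M$, where $M\ge1/T$, and
\begin{equation}\label{Fc}
[F]_{(1+T)^\delta}(x)\le T^{K\sqrt\delta+1}\ee^{-|x|/2\sqrt T}.
\end{equation}
Put $\bar F=P_TF$ and $\Pi_F(\rho)=\sum_xx\,\partial_x\bar F(\rho)$. Then
\[
\|\Pi_F\|_{C^5}\le MT^{1/2+C\sqrt\delta},\qquad\|\Pi_F\|_{C^{K-1}}\le T^{K(\sqrt\delta+\delta)+d+2}.
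\]
Moreover, for every $\eta$, with $u=\Phi_{t-2T}\eta$ and $\rho=u(0)$,
\[
P_{t-T}F(\eta)=\bar F(\rho)+\Pi_F(\rho)\cdot\nabla u(0)+O\big(MT^{C\sqrt\delta}(T/t)^{3/4}+MT^{-\alpha/8}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{Fc} and (H1), the derivatives of $F$ and $\bar F$ of order at most $K$ have total norm at most $T^{K(\sqrt\delta+\delta)+d}$. Those that involve a site outside the ball $\Gamma$ of radius $T^{1/2+\kappa}$ are negligible. So \eqref{LK} gives
\begin{equation}\label{DF}
\|D^kF\|+\|D^k\bar F\|\lesssim MT^{2k\sqrt\delta},\qquad k\le K,
\end{equation}
and the bounds on $\Pi_F$ follow.

Let $\xi=\eta_{t-2T}$, so that $P_{t-T}F(\eta)=\E\bar F(\xi)$. By Lemma~\ref{l.cons}(a),(b), the following holds in the ball of radius $T^{1/2+\zeta}$, except with negligible probability at scale $T$. All boxes of side $\lceil(\log T)^{2/5}\rceil$ have density within $\frac1{20}$ of $\rho$, and all averages of $\xi-u$ over cells of side $\lceil T^{1/4}\rceil$ are $O(T^{-\alpha/2})$. Fix such a $\xi$, and give the ball type $1$ if $\rho\ge\frac12$ and type $0$ otherwise.

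We compare $\bar F(\xi)$ with $\bar F(u)$ along the profiles $v_y=(1-y)\xi+yu$. By \eqref{DF}, the interval $y\le T^{-\alpha/7}$ contributes $O(MT^{-\alpha/8})$. For larger $y$, let $\xi'$ have the product law with means $v_y$. Since $\partial_x\bar F$ does not depend on the site $x$, up to a negligible term
\[
\frac{\dd}{\dd y}\bar F(v_y)=\E\langle w_0,P_TF\rangle_{\xi'},\qquad
w_0(\{x\})=(u-\xi)(x)\,\frac{\mathbf 1\{x\text{ is active in }\xi'\}}{\P(x\text{ is active in }\xi')},\quad x\in\Gamma .
\]
Here $|w_0|\le3T^{\alpha/7}$. By Hoeffding's inequality, except with negligible probability, $\xi'$ is good and the cell averages of $w_0$ are $O(T^{-\alpha/2})$ for all cells inside $\Gamma$. Apply Proposition~\ref{p.step} with $k=1$ and $\sigma=T$. By Lemma~\ref{l.cons}(c) and Lemma~\ref{l.pde}(b), the output satisfies
\[
|w|\le T^{C\kappa}\big(T^{\alpha/7-\alpha/3}+T^{-\alpha/2}\big)\le T^{-\alpha/7}.
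\]
Since $|\langle w,F\rangle|\le\|w\|\,\|DF\|$, we conclude that $\bar F(\xi)=\bar F(u)+O(MT^{-\alpha/8})$.

Finally, expand $\bar F(u)$ around the constant profile $\rho$. On $\Gamma$, Lemma~\ref{l.pde}(a) gives
\[
|u(x)-\rho|^2+|u(x)-\rho-x\cdot\nabla u(0)|\lesssim T^{2\kappa}(T/t)^{3/4},
\]
and \eqref{DF} completes the proof.
\end{proof}

\subsection{Correction of the diffusion matrix}\label{ss.close}

\begin{proof}[Proof of \eqref{Psi} and of {\rm(H2)} at time $t$]
Let $t\in[T_n,T_{n+1})$ with $n\ge1$, and put $T=T_{n-1}$. Since $t\le T^{1+3\theta}$, the second error term in Lemma~\ref{l.exp} is smaller than the first. Put $\Upsilon=T^{C\sqrt\delta}(T/t)^{1/4}$.

First take $F=m_T(0)$. Translation invariance and conservation of particles give $\bar F(\rho)=\rho$, and hence $\sum_x\partial_x\bar F(\rho)=1$. For $F=m_T(e)-m_T(0)$, with $e$ a fixed lattice vector, it follows that $\bar F(\rho)=0$ and $\Pi_F=e$. By (H2) at time $T$ we may take $M\lesssim T^{-1/2}$ in this case. Lemma~\ref{l.exp} yields
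\begin{equation}\label{grad}
m_t(0)=\rho+O(\Upsilon),\qquad m_t(e)-m_t(0)=e\cdot\nabla u(0)+O(t^{-1/2}\Upsilon).
\end{equation}
With Lemma~\ref{l.pde}(a), this proves the first half of (H2).

Next take $F_i=\mathcal E^{\Psi_{n-1},i}_T$ and $M=T^{-1/2-2\alpha}$. To check \eqref{Fc}, extend $m_T(x)$ multi-affinely in the coordinates in $B$. Then $\partial_B\Psi_{n-1}(m_T(x))$ is the integral of a mixed partial derivative over $[0,1]^B$. By the chain rule it is at most $\|\Psi_{n-1}\|_{C^K}$ times a sum, over the partitions of $B$, of the products $\prod_l\|\partial_{B_l}m_T(x)\|$. So \eqref{Fc} follows from (H1) and \eqref{Psi}.

Since $F_i$ is odd under inversion, $\bar F_i(\rho)=0$. This is the only place where we use the inversion symmetry. Define $\Psi_n=\Psi_{n-1}+\Psi^*$, where
\[
\Psi^*_{il}(\rho)=-\int_0^\rho(\Pi_{F_i})_l(\rho')\,\dd\rho',\qquad\rho\in[0,1],
\]
and extend $\Psi^*$ to $\R$ with a comparable $C^6$ norm. This definition does not depend on $t$. The bounds on $\Pi_F$ give \eqref{Psi}, because $\sqrt\delta\ll\theta$ and $K$ is large. Summing \eqref{Psi} over $n$ shows that $\Psi_n$ is admissible.

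By Lemma~\ref{l.cons}(b) with $\varrho=1$, the random variable $m_T(x)(\eta_{t-T})$ has mean $m_t(x)$ and variance $O(T^{-7/5})$. Therefore
\[
\mathcal E_t^{\Psi_n,i}=P_{t-T}F_i+\sum_l\nabla^i_l\Psi^*_{il}(m_t)+O(T^{-7/5}).
\]
By Lemma~\ref{l.exp} and \eqref{grad}, the first two terms equal $\Pi_{F_i}(\rho)\cdot\nabla u(0)$ and its negative, each up to $O(T^{-2\alpha}t^{-1/2}\Upsilon)$, with a larger $C$ in $\Upsilon$. Hence
\[
\|\mathcal E_t^{\Psi_n,i}\|\lesssim t^{-1/2-2\alpha}\,T^{C\sqrt\delta}\,(T/t)^{1/4-2\alpha}\le t^{-1/2-2\alpha}\,T^{C\sqrt\delta-\theta/20}.
\]
This proves (H2), and completes the proof of Proposition~\ref{p.ind}.
\end{proof}

\subsection{Proof of the main results}\label{ss.proofs}

Let $\Psi=\lim_n\Psi_n$. The proofs of Lemmas~\ref{l.cons} and~\ref{l.exp} apply unchanged when $\Phi$ is defined with $\Psi$, now at all times. Constants may from here on depend on all parameters.

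\begin{proof}[Proof of Theorem~\ref{t.1}]
Let $f$ be local. It satisfies \eqref{Fc} for all large $T$. By Lemma~\ref{l.exp},
\begin{equation}\label{le}
P_{t-T}f(\eta)=P_Tf\big(\Phi_{t-2T}\eta(0)\big)+O(T^{-\theta/3}),\qquad t\ge T^{1+\theta}.
\end{equation}
By \eqref{DF}, $\rho\mapsto P_Tf(\rho)$ has Lipschitz constant $O(T^{2\sqrt\delta})$. If $\eta$ is Bernoulli with density $\rho$, then Lemma~\ref{l.pde}(c) gives $\E|\Phi_{t-2T}\eta(0)-\rho|\lesssim t^{-1/4}$. Averaging \eqref{le}, we get $|P_{t-T}f(\rho)-P_Tf(\rho)|\lesssim T^{-\theta/3}$ for all $t\ge T^{1+\theta}$.

So the law of the process started from the Bernoulli measure converges to a measure $\mu_\rho$, and $|\mu_\rho(f)-P_Tf(\rho)|\lesssim T^{-\theta/3}$. The limit is stationary, is translation invariant and has density $\rho$. Optimising over $T$ shows that $\rho\mapsto\mu_\rho(f)$ is H\"older continuous.

The first estimate in the theorem follows from \eqref{le} with $t=T^{1+\theta}$. The second follows from (H2), \eqref{Psi} and \eqref{grad}. In both cases, Lemma~\ref{l.pde}(a) allows us to shift the time in $\Phi$ by $O(T)$.
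\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.2}]
Take boxes of side $\lceil\sqrt N\rceil$. By Lemma~\ref{l.cons}(a),(b),
\[
\sup_{z,\eta}\ \E_\eta\big|X^z(\eta_{tN^2})-\Phi_{tN^2}\eta(z)\big|\to0 .
\]
By scaling, $\Phi_{tN^2}\eta_0(Nx)=\Phi_t[\tilde\eta_0(N\cdot)](x)$. This converges in probability to $\Phi_tu_0(x)$ by Lemma~\ref{l.pde}(c), where we let first $N\to\infty$ and then $\varrho\downarrow0$. Integration against a test function completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.3}]
Let $\mu$ be stationary, and let $\mathsf m_t$ be the law of $\Phi_t\eta(0)$ under $\mu$. By Theorem~\ref{t.1}, for every local $f$,
\[
\mu(f)=\mu(P_tf)=\int\mu_\rho(f)\,\mathsf m_t(\dd\rho)+O(t^{-a}).
\]
Any weak limit point $\mathsf m$ of $(\mathsf m_t)$ therefore represents $\mu$.

For uniqueness, apply Lemma~\ref{l.cons}(a),(b) to Bernoulli initial data and let $t\to\infty$. This shows that, under $\mu_\rho$, the box averages $X^0$ converge to $\rho$ in probability as $\varrho\to\infty$. Hence $\mathsf m$ is the limit law of the box averages under $\mu$.
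\end{proof}

\appendix

\section{Estimates for the macroscopic equation}\label{s.app}

\begin{proof}[Proof of Lemma~\ref{l.pde}]
We use a fixed point in a scale-invariant space, in the manner of \cite{KoL}. Consider the norms
\[
\|u\|_{\mathsf X}=\sup_t\big(\|u_t\|+t^{1/2}\|\nabla u_t\|+t^{3/4}[\nabla u_t]_{C^{1/2}}\big),\qquad
\|f\|_{(c)}=\sup_tt^c\big(\|f_t\|+t^{1/4}[f_t]_{C^{1/2}}\big).
\]
Put $\mathcal Sf(t)=\int_0^t\ee^{(t-s)\Delta}f_s\,\dd s$. Split the integral at $t/2$. On the first half use $\|\nabla^n\ee^{s\Delta}f\|\lesssim s^{-n/2}\|f\|$, and on the second half use this bound or the classical Schauder estimate for the heat equation. This gives
\[
\|\mathcal S\nabla f\|_{\mathsf X}\lesssim\|f\|_{(1/2)},\qquad
\|\mathcal S\nabla^2f\|_{(\alpha)}\lesssim\|f\|_{(\alpha)},\qquad
\|\mathcal S\nabla g\|_{(\alpha)}\lesssim\sup_tt^{1/2+\alpha}\|g_t\|,
\]
with constants that depend only on $d$.

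(a) The map $u\mapsto\ee^{t\Delta}u_0+\mathcal S\dv((\Psi'(u)-I)\nabla u)$ is a contraction on a ball of $\mathsf X$ whose radius depends only on $d$. Its fixed point defines $\Phi_tu_0$, and takes values in $[0,1]$ by the maximum principle. Duhamel's formula from time $t'$ gives $\|u_t-u_{t'}\|\lesssim(1-t'/t)^{1/2}$. Interpolation with $[\nabla u]_{C^{1/2}}$ gives the bound on the gradients.

(b) The contraction is $C^2$ with bounded derivatives, and so is its fixed point as a function of $u_0$. The linearised equation $\partial_tg=\sum\partial_i\partial_l(\Psi'_{il}(u)g)$ is the forward equation of the stated diffusion. On $[t/2,t]$ the coefficients are H\"older continuous on the parabolic scale $\sqrt t$, so the fundamental solution has a Gaussian upper bound \cite[Chapter 1]{Fri}. On $[0,t/2]$ the diffusion is a martingale with Gaussian tails. Together these bound the transition density from any time $s\le t/4$ to time $t$.

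As a function of $(s,x)$, this density solves the backward equation, whose coefficients are within $\iota$ of the identity. For a fixed $q>d+2$, the interior $W^{1,2}_q$ estimate for the heat operator \cite{Kr} extends to such coefficients by perturbation. Sobolev embedding then gives the gradient bound.

(c) Integrate (b) along the segment from $u_0'$ to $u_0$, and replace $\pi_t(\cdot,z)\ge0$ by a constant on each cube.

(d) The difference $v=w-\Phi_tw_0$ satisfies
\[
v=\mathcal S\sum_{i,l}\partial_i\partial_l\big(\Psi(w)-\Psi(w-v)-vI+f\big)_{il}+\mathcal S\dv g .
\]
By the gradient bounds on $w$ and $w-v$, we have $\|\Psi(w)-\Psi(w-v)-vI\|_{(\alpha)}\le C\iota\|v\|_{(\alpha)}$, with $C=C(d,C')$. The norm $\|v\|_{(\alpha)}$ is finite on bounded time intervals, so this term can be absorbed. The terms with $f$ and $g$ are bounded because $\alpha<\frac14$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.bar}]
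Let the covariance rates be $2\mathbf a$ with $\Lambda^{-1}I\le\mathbf a\le\Lambda I$, where $\Lambda=1+C\iota$. The function $g(v,x)=v^{-d/2\Lambda^2}\ee^{-|x|^2/4\Lambda v}$ satisfies
\[
\frac1g\sum_{i,l}\mathbf a_{il}\partial_i\partial_lg=-\frac{\operatorname{tr}\mathbf a}{2\Lambda v}+\frac{x\cdot\mathbf ax}{4\Lambda^2v^2}\le-\frac d{2\Lambda^2v}+\frac{|x|^2}{4\Lambda v^2}=\frac{\partial_vg}g .
\]
Hence $s\mapsto\prod_lg(\varrho^2+t-s,\xi^l_s-y_l)$ is a supermartingale. The claim follows from Markov's inequality.
\end{proof}

\end{document}
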